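\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\tM}{\widetilde M}
\newcommand{\bn}{{\mathbf n}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\epsilon}
\newcommand{\mi}{\mu_{\rm inv}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\defeq}{\stackrel{\rm def}{=}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\title[Failure of the fractal Weyl law]
{Invariant measures and the failure of the fractal Weyl law for convex obstacles}
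\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper concerns the number of resonances which several convex obstacles produce in a strip below the real axis. We lower the exponent in the fractal Weyl upper bound of Nonnenmacher, Sj\"ostrand and Zworski \cite{NSZ}, and we use the new bound to disprove the fractal Weyl law for convex obstacles in high dimensions.

An {\em Ikawa configuration} is a union $\cO=\bigcup_{j=1}^J\cO_j\subset\RR^n$ of $J\geq3$ bounded open convex sets, with smooth boundaries of positive curvature, such that
\[
\overline\cO_k\cap\text{convex hull}(\overline\cO_i\cup\overline\cO_j)=\emptyset\,,\qquad k\notin\{i,j\}\,.
\]
Its resonances are the poles of the continuation of $(-\Delta-\lambda^2)^{-1}$, where $\Delta$ is the Dirichlet Laplacian outside $\cO$. Counting with multiplicity, we put
\[
\cN(\alpha,r)\defeq\#\{\text{resonances }\lambda\;:\;r\leq\Re\lambda\leq r+1\,,\ \Im\lambda\geq-\alpha\}\,.
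\]
Let $F$ be the billiard map on the ball bundle $B^*\partial\cO$, viewed as a subset of $\RR^{2n}$, and let $\cT$ be its trapped set. We write $2\mu_M$ and $2\mu_H$ for the upper Minkowski and Hausdorff dimensions of $\cT$. The trapped set of the flow then has dimensions $2\mu_M+1$ and $2\mu_H+1$. By \cite[Theorem 1]{NSZ}, for every $\alpha$,
\begin{equation}\label{e:NSZ}
\cN(\alpha,r)=O(r^{\mu_M+0})\,,\qquad r\to\infty\,,
\end{equation}
and the $+0$ can be dropped if $\cT$ is of pure dimension. The {\em fractal Weyl law} is the conjecture that this exponent is attained for large $\alpha$; see \cite{LSZ}, \cite[\S1]{NSZ}, \cite{No} and \cite[Conjecture 5]{Zw2}.

Partition $\RR^{2n}$ into cubes $Q$ of side $\eps$. For a probability measure $\nu$ on $\cT$ let $H_\eps(\nu)=-\sum_Q\nu(Q)\log\nu(Q)$, and define
\begin{equation}\label{e:mi}
2\mi\defeq\limsup_{\eps\to0}\ \sup_{\nu\ F\text{-invariant}}\ \frac{H_\eps(\nu)}{\log(1/\eps)}\,.
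\end{equation}
The supremum over all probability measures would give $2\mu_M$, so $\mi\leq\mu_M$. Our first result says that only invariant measures matter.

\begin{thm}\label{t:1}
For every Ikawa configuration and every $\alpha>0$,
\[
\cN(\alpha,r)=O(r^{\mi+0})\,.
\]
\end{thm}

The gain over \eqref{e:NSZ} can be arbitrarily large.

\begin{thm}\label{t:2}
{\rm(a)} For every $n\geq56$ there is an Ikawa configuration of three obstacles in $\RR^n$ for which $\cT$ is of pure dimension and $\mi<\mu_M$.

{\rm(b)} Let $0<\beta\leq1/2$ and $\eta>0$. For every sufficiently large $n$ there is an Ikawa configuration in $\RR^n$ with
\[
\mi<\beta/2+\eta\,,\qquad\mu_H\geq\beta\,,\qquad\mu_M>1/\eta\,.
\]
The last inequality also holds for the lower Minkowski dimension.
\end{thm}

Thus the fractal Weyl law is false, however wide the strip, and it remains false if the Minkowski dimension is replaced by the Hausdorff dimension. For instance, there are obstacles with $\mu_M>100$ and $\cN(\alpha,r)=O(r^{1/100})$ for all $\alpha$. We do not decide the conjecture for $n<56$ or for generic obstacles, and we prove no lower bound on $\cN$.

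In the plane $\mi=\mu_H=\mu_M$, by the dimension formul{\ae} of \cite{MM,Yo}, so Theorem \ref{t:1} gives nothing new there. The next result improves \eqref{e:NSZ} in narrow strips for all planar configurations. Let $E^u$ be the unstable bundle of $\cT$, let $\tau$ be the distance to the next reflection, and put
\[
\varphi=\log|\det dF|_{E^u}|\,,\qquad\psi=-\log\|(dF|_{E^u})^{-1}\|\,,
\]
using a Riemannian metric for which $\psi>0$. We denote by $P$ the topological pressure of $F|_\cT$.

\begin{thm}\label{t:3}
Let $n\geq2$. If $\alpha>0$, $m>0$ and $0\leq p\leq1$ satisfy
\begin{equation}\label{e:P}
P\big(p(\alpha\tau-\varphi/2)-(1-p/2)\,m\,\psi\big)<0\,,
\end{equation}
then $\cN(\alpha,r)=O(r^m)$.
\end{thm}

For $p=1$ the exponent tends to $0$ at the edge of the resonance free strip of Ikawa \cite{Ik}, when that strip exists. If $n=2$, then $\psi=\varphi$, and $\mu=\mu_M$ solves $P(-\mu\varphi)=0$. Let $\nu_0$ be the equilibrium state of $-\mu\varphi$ and let $\lambda_{\max}$ be the maximum of $\int\varphi\,d\nu$ over invariant $\nu$. The classical decay rate $\gamma_{\rm cl}$ is defined by $P(\gamma_{\rm cl}\tau-\varphi)=0$. Put
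\[
\sigma(\alpha)=-\frac{P(2\alpha\tau-\varphi)}{\lambda_{\max}}\,,\qquad
\alpha_*=\frac{1-\mu}2\,\frac{\int\varphi\,d\nu_0}{\int\tau\,d\nu_0}\,.
\]

\begin{thm}\label{t:4}
Let $n=2$. For $\alpha<\gamma_{\rm cl}/2$ we have
\[
\cN(\alpha,r)=O(r^{\max(\mu-\sigma(\alpha),0)+0})\,.
\]
For every $\alpha<\alpha_*$ there is $m<\mu$ with $\cN(\alpha,r)=O(r^m)$. Moreover $\alpha_*>\gamma_{\rm cl}/2$, unless all closed rays have the same Lyapunov exponent per unit length, in which case $\alpha_*=\gamma_{\rm cl}/2$.
\end{thm}

Fractal upper bounds go back to Sj\"ostrand \cite{Sj}, and to Sj\"ostrand and Zworski \cite{SZ} for windows of the size considered here. Smaller exponents in narrow strips were found by Naud \cite{Na} and Dyatlov \cite{Dy} for hyperbolic quotients, with recent refinements by Cunningham \cite{Cu} and Soares \cite{So}, and by Dyatlov and Jin \cite{DJ} for baker's maps. For obstacles the closest work is by Vacossin, in the plane. He established a spectral gap \cite{Va1} and the exponent $\mu-\sigma(\alpha)/6$ for $\alpha<\gamma_{\rm cl}/2$ \cite{Va2}. Theorem \ref{t:4} multiplies that gain by six, and it gives a gain beyond $\gamma_{\rm cl}/2$ apart from the stated exception. To our knowledge \eqref{e:NSZ} had not been improved for large $\alpha$ in any dimension.

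Bony, Fujii\'e, Ramond and Zerzeri \cite{BFRZ} recently constructed semiclassical operators with fewer resonances than the dimension of the trapped set predicts. Their trapped sets consist of two fixed points and of trajectories leading from the first to the second, which is impossible for a reversible flow. In Theorem \ref{t:2} the flow is reversible, uniformly hyperbolic and transitive on the trapped set, and the operator is the Dirichlet Laplacian.

\medskip

Let us indicate the ideas of the proofs. With $h=1/r$, resonances are the values of $z$ for which a quantization $M(z)$ of $F$ has eigenvalue $1$. The bound \eqref{e:NSZ} counts all cells of size $h^{1/2}$ which meet $\cT$. We observe that it suffices to count a family of cells which {\em every long trapped orbit visits}: once these cells are removed, $M$ is nilpotent modulo $O(h^\infty)$. A minimax argument produces such a family with $h^{-\mi-0}$ elements. For Theorem \ref{t:3} we factor a high power of $M$ through a matrix indexed by itineraries and estimate its singular values.

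For Theorem \ref{t:2} we show that a large class of affine horseshoes occurs, up to a bi-Lipschitz conjugacy, as trapped sets of Ikawa configurations. We then use horseshoes modelled on the carpets of Bedford \cite{Be} and McMullen \cite{Mc}. In part (b) we also arrange that no invariant measure is large in both the stable and the unstable direction, a phenomenon which goes back to McCluskey and Manning \cite{MM}.

In \S\ref{s:pr} we recall the reduction of \cite{NSZ} and prove the lemmas common to both upper bounds. Theorem \ref{t:1} is proved in \S\ref{s:inv}, and Theorems \ref{t:3} and \ref{t:4} in \S\ref{s:nar}. The last two sections are purely classical: the obstacles are built in \S\ref{s:obs} and their dimensions are estimated in \S\ref{s:app}.

\section{Preliminaries}\label{s:pr}

\subsection{The billiard map}

The map $F$ is a smooth symplectomorphism on the open set of rays which leave one obstacle and meet another, both transversally. We use two standard facts \cite{Ik,PS}. The set $\cT$ of points with a full orbit is compact and hyperbolic. The sequence of obstacles visited, or {\em itinerary}, defines a homeomorphism from $\cT$ onto
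\[
\Sigma=\{\omega\in\{1,\dots,J\}^\ZZ\;:\;\omega_j\neq\omega_{j+1}\text{ for all }j\}\,,
\]
which conjugates $F$ to the shift.

Let $Z$ be a compact subset of the domain of $F$, specified in Proposition \ref{p:NSZ}. An {\em $\eps$-chain} is a sequence $\rho_0,\dots,\rho_{N-1}$ in $Z$ with $|F(\rho_j)-\rho_{j+1}|\leq\eps$. We need the following form of the shadowing lemma.

\begin{lem}\label{l:sh}
There is $C_1$ such that the following holds for small $\eps$, with $N_1=\lceil C_1\log(1/\eps)\rceil$. If $\rho_0,\dots,\rho_{N-1}$ is an $\eps$-chain, $\rho\in\cT$, and $F^j(\rho)$ lies on the same obstacle as $\rho_j$ for $0\leq j<N$, then
\[
|\rho_j-F^j(\rho)|\leq C_1\eps\,,\qquad N_1\leq j\leq N-N_1\,.
\]
\end{lem}

\begin{proof}
Given $\gamma>0$ there is $k$ such that, for small $\eps$, $|\rho_j-F^j(\rho)|\leq\gamma$ when $k\leq j<N-k$. Otherwise we could recenter and pass to a limit, obtaining two distinct full orbits with the same itinerary.

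For such $j$ write $\rho_j=F^j(\rho)+v_j$ in a chart, so that $v_{j+1}=dF\,v_j+O(\eps+\gamma|v_j|)$. Let $|v|$ be the maximum of the adapted norms of the stable and unstable components. We estimate the stable component of $v_j$ from $v_{j-1}$, and the unstable one from $v_{j+1}$. For small $\gamma$ this gives, with some $\theta<1$,
\[
|v_j|\leq\theta\max(|v_{j-1}|,|v_j|,|v_{j+1}|)+C\eps\,.
\]
By iteration, $|v_j|\leq C\theta^l+C\eps/(1-\theta)$ if $k+l\leq j<N-k-l$.
\end{proof}

\subsection{The monodromy operator}

Put $h=1/r$, $d=n-1$ and $z=\frac ih(h^2\lambda^2-1)$, and fix $\alpha'>\alpha$. For small $h$ the resonances counted by $\cN(\alpha,r)$ correspond to points of $[0,\alpha+\alpha']+i[-1,3]$. The following is the content of \cite[Definition 2.1, Proposition 6.3, Theorem 5]{NSZ} and of the proof of Theorem 1 in \S6.3 there; see also \cite{Va2}.

\begin{prop}\label{p:NSZ}
There are $R,C_0>0$ and a compact subset $Z$ of the domain of $F$ with the following property. For every $N_0$ and $h<h_0(N_0)$ there are operators $M(z)$ and $\tM(z)$ on $L^2(\partial\cO)$, holomorphic in
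\[
z\in\Omega\defeq(-R-1,2\alpha')+i(-4,4)\,,
\]
such that, uniformly in $z$:

{\rm(i)} $M(z)$ is an $h$-Fourier integral operator of class $I_{0+}$, associated with the graph of $F$ over $Z$, and $\|M(z)\|\leq C_0$, $\|M(-R)\|\leq1/4$;

{\rm(ii)} $\tM(z)=M(z)+O(h^{N_0})$, and the range of $\tM(z)$ lies in a space of dimension $O(h^{-d})$ independent of $z$;

{\rm(iii)} the resonances correspond, with multiplicities, to the zeros of $\det(I-\tM(z))$.
\end{prop}

Here $M$ is the operator which solves the outgoing Dirichlet problem outside one obstacle and restricts the solution to the others, truncated and conjugated by $\exp(T\log(1/h)g_0^w)$. The parameter $N_0$ only affects $T$. As $g_0\circ F\geq g_0$, the conjugation does not increase the modulus of the symbol, which is why $C_0$ and $R$ do not depend on $N_0$.

Near $\cT$ the function $g_0$ vanishes, and $M$ is an ordinary Fourier integral operator given by geometric optics \cite[Appendix II]{Ge}, \cite[\S6.2]{NSZ}. The transport equation for a solution $ae^{i\phi/h}$ gives $\operatorname{div}(|a|^2\nabla\phi)=(\Re z)|a|^2$, so the flux in a tube of rays is multiplied by $e^{\tau\Re z}$. Hence the principal symbol of $M$ satisfies
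\begin{equation}\label{e:sym}
|\sigma_M|=e^{\tau\Re z/2}\,(\varkappa/\varkappa\circ F)^{1/2}\quad\text{on }\cT\,,
\end{equation}
where $\varkappa>0$ is the cosine of the angle of incidence. This is used only in \S\ref{s:nar}.

Upper bounds for $\cN$ will come from the next lemma.

\begin{lem}\label{l:count}
Let $1\leq N\leq L\log(1/h)$, with $L$ independent of $N_0$, and let $\cR=\cR(h)\geq1$. Suppose that, uniformly for $z\in\Omega$, $M(z)^N$ is the sum of an operator of rank at most $\cR$ and an operator of norm $O(h^n)$. Then $\cN(\alpha,r)=O(\cR\log r)$.
\end{lem}

\begin{proof}
Choose $N_0$ so large that $\tM^N=M^N+O(h^n)$. The singular values $s_j$ of $\tM^N$ are bounded by $h^{-C}$, they are $O(h^n)$ for $j>\cR$, and only $O(h^{-d})$ of them are nonzero. Hence $f(z)=\det(I-\tM(z)^N)$ satisfies
\[
\log|f|\leq\sum_j\log(1+s_j)\leq C\cR\log(1/h)\quad\text{on }\Omega\,.
\]
At $z=-R$ we have $\|\tM^N\|\leq1/2$, so $\log|f(-R)|\geq-2\sum_js_j\geq-C\cR$. Map $\Omega$ conformally to a disc centered at the image of $-R$. Jensen's formula shows that $f$ has $O(\cR\log(1/h))$ zeros in any fixed compact subset of $\Omega$. Finally, $\det(I-\tM)$ divides $f$.
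\end{proof}

\subsection{Propagation along chains}

Fix $0<\delta<1/2$ and put $\eps=h^\delta$. We use a quantization $\Op$ on $\partial\cO$ with $\Op(1)=I$, and the class $S_\delta$ of symbols with $\partial^\beta a=O(\eps^{-|\beta|})$; see \cite{Zw1} and \cite[\S3]{DG}. Our symbols are locally constant outside a fixed compact set and lie in bounded subsets of $S_\delta$, so all remainders below are uniform. A {\em cutoff to} a set $Y$ is a symbol with values in $[0,1]$, equal to $1$ near $\overline Y$ and supported within distance $\eps$ of $Y$, or else its quantization. Cutoffs are obtained by mollifying indicator functions.

Recall that $\Op(a)\Op(b)=\Op(c)+O(h^\infty)$ with $\supp c\subset\supp a\cap\supp b$. By Egorov's theorem in $S_\delta$,
\begin{equation}\label{e:Eg}
\supp b\cap F(Z\cap\supp a)=\emptyset\ \Longrightarrow\ \Op(b)M\Op(a)=O(h^\infty)\,.
\end{equation}

\begin{lem}\label{l:chain}
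Let $N=O(\log(1/h))$ and $A_j=\Op(a_j)$, $0\leq j<N$. If there is no $\eps$-chain with $\rho_j\in\supp a_j$ for all $j$, then
\[
MA_{N-1}\cdots MA_1MA_0=O(h^\infty)\,.
\]
\end{lem}

\begin{proof}
Let $Y_j$ be the compact set of endpoints of $\eps$-chains $\rho_0,\dots,\rho_j$ with $\rho_i\in\supp a_i$. Let $B_j=\Op(b_j)$ be a cutoff to $F(Y_j)$; in particular $B_{N-1}=0$. We have $Z\cap\supp a_{j+1}\cap\supp b_j\subset Y_{j+1}$, so \eqref{e:Eg} gives
\[
(I-B_0)MA_0=O(h^\infty)\,,\qquad(I-B_{j+1})MA_{j+1}B_j=O(h^\infty)\,.
\]
The norms $e_j=\|(I-B_j)MA_j\cdots MA_0\|$ therefore satisfy $e_{j+1}\leq Ce_j+C^jO(h^\infty)$. Since $C^N$ is bounded by a power of $1/h$, we get $e_{N-1}=O(h^\infty)$.
\end{proof}

\begin{lem}\label{l:rank}
Let $A=\Op(a)$, with $a$ supported in a union of $K$ balls of radius $O(\eps)$. There is an orthogonal projector $\Pi$ of rank $O(Kh^{-d(1-2\delta)})$ such that $\Pi A=A+O(h^\infty)$.
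\end{lem}

\begin{proof}
Let $B$ be a cutoff to $\supp a$, and let $\Pi$ be the spectral projector of $B^*B$ on $[1/2,\infty)$. Then $\rank\Pi\leq2\|B\|_{\rm HS}^2\leq Ch^{-d}K\eps^{2d}$. By the spectral theorem, $\|(I-\Pi)A\|\leq2\|(I-B^*B)A\|=O(h^\infty)$.
\end{proof}

\section{Upper bounds and invariant measures}\label{s:inv}

\subsection{Cells visited by all long chains}

Let $H=\sup_\nu H_\eps(\nu)$, the supremum being over invariant measures. We begin with a minimax statement familiar in information theory.

\begin{lem}\label{l:mm}
There is a probability vector $(\pi_Q)$, indexed by the cubes meeting $\cT$, such that $-\sum_Q\nu(Q)\log\pi_Q\leq H$ for all invariant $\nu$.
\end{lem}

\begin{proof}
The vectors $(\nu(Q))_Q$ form a convex set. Let $\pi$ maximize the entropy on its closure; the maximum is $H$. For $\nu$ invariant and $0<s<1$ put $\pi^s_Q=(1-s)\pi_Q+s\nu(Q)$. Gibbs's inequality gives $-\sum\pi_Q\log\pi^s_Q\geq H$, and hence
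\[
H\geq-\sum_Q\pi^s_Q\log\pi^s_Q\geq(1-s)H-s\sum_Q\nu(Q)\log\pi^s_Q\,.
\]
Thus $-\sum\nu(Q)\log\pi^s_Q\leq H$, and we let $s\to0$.
\end{proof}

\begin{prop}\label{p:cut}
Let $\eta>0$. For small $\eps$ there are an integer $N=O(\log(1/\eps))$ and a set $X\subset\cT$ with $\#X\leq e^{(1+\eta)H}$, such that every $\eps$-chain of $N$ points comes within $C_2\eps$ of $X$. Here $C_2=C_1+\sqrt{2n}$.
\end{prop}

\begin{proof}
Let $X$ consist of one point of $\cT$ from each cube with $\pi_Q\geq e^{-(1+\eta)H}$. Since $\sum\pi_Q=1$, the bound on $\#X$ holds. Let $N$ be the least integer with $N+1\leq(1+\eta)(N-2N_1)$.

Consider an $\eps$-chain of $N$ points. If it starts and ends on the same obstacle, append a different letter to its itinerary. Repeating the result gives a periodic element of $\Sigma$, and so a point $\rho\in\cT$ with $F^{N'}(\rho)=\rho$, $N'\in\{N,N+1\}$, to which Lemma \ref{l:sh} applies. Let $Q_j$ be the cube containing $F^j(\rho)$. Lemma \ref{l:mm}, for the invariant measure on this orbit, gives
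\[
\sum_{0\leq j<N'}-\log\pi_{Q_j}\leq(N+1)H\leq(1+\eta)(N-2N_1)H\,.
\]
All terms are nonnegative, so $-\log\pi_{Q_j}\leq(1+\eta)H$ for some $j$ with $N_1\leq j<N-N_1$. Then $Q_j$ meets $X$, and $|\rho_j-F^j(\rho)|\leq C_1\eps$.
\end{proof}

\subsection{Proof of Theorem \ref{t:1}}

Take $X$ and $N$ from Proposition \ref{p:cut}, with $\eps=h^\delta$. Let $A=\Op(a)$ be a cutoff to the $C_2\eps$-neighbourhood of $X$, and put $B=M(I-A)$. No $\eps$-chain of $N$ points stays in $\supp(1-a)$, so $B^N=O(h^\infty)$ by Lemma \ref{l:chain}. With $\Pi$ from Lemma \ref{l:rank} we have $M=B+M\Pi A+O(h^\infty)$, and therefore
\[
M^N=\sum_{j=0}^{N-1}(B+M\Pi A)^{N-1-j}\,M\Pi A\,B^j+O(h^\infty)\,.
\]
The sum has rank at most $N\rank\Pi$. For small $h$, \eqref{e:mi} gives $H\leq(2\mi+\eta)\log(1/\eps)$. By Lemma \ref{l:count},
\[
\cN(\alpha,r)=O\big(r^{d(1-2\delta)+\delta(1+\eta)(2\mi+\eta)}(\log r)^2\big)\,.
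\]
It remains to take $\delta$ close to $1/2$ and $\eta$ close to $0$.\qed

\section{Upper bounds in narrow strips}\label{s:nar}

Assume \eqref{e:P}. Choose $\alpha'>\alpha$ and $0<m'<m$ for which it still holds, and put $f=\alpha'\tau-\varphi/2$.

A {\em word} of length $|v|=k$ is a sequence $v=(v_0,\dots,v_k)$ of letters with $v_j\neq v_{j+1}$. In a concatenation $uv$ the last letter of $u$ is identified with the first letter of $v$. If $M_{ij}:L^2(\partial\cO_j)\to L^2(\partial\cO_i)$ are the components of $M$, we put $M_v=M_{v_kv_{k-1}}\cdots M_{v_1v_0}$. As $M_{ii}=0$, we have $M^N=\sum_{|w|=N}M_w$.

For a H\"older function $g$ let $g(v)=\sum_{j<k}g(F^j\rho)$, where $\rho\in\cT$ is a chosen point whose itinerary starts with $v$. Another choice changes $g(v)$ by $O(1)$. If $\rho,\rho'\in\cT$ both follow the word $u$ up to time $0$ and the word $v$ from time $0$ on, then
\begin{equation}\label{e:diam}
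|\rho-\rho'|\leq C(e^{-\psi(u)}+e^{-\psi(v)})\,.
\end{equation}
To see this, compare both points with the point having the past of $\rho$ and the future of $\rho'$, and use bounded distortion along the unstable and stable leaves. The rate on $E^s$ is also governed by $\psi$, because $E^s$ is dual to $E^u$ through the symplectic form.

\subsection{A dispersion estimate}

The next lemma is a local, short time version of the hyperbolic dispersion estimate; compare \cite{NZ} and the propagation of coherent states in \cite{Va2}.

\begin{lem}\label{l:disp}
There is $\kappa>0$ with the following property for all $\delta\in[\frac12-\frac1{100d},\frac12)$. Let the itinerary of $\rho\in\cT$ start with $v$, where $k=|v|\leq\kappa\log(1/h)$. Let $A$ and $A'$ be cutoffs supported within $O(\eps)$ of $\rho$ and of $F^k(\rho)$. Then for $z\in\Omega$,
\[
\|A'M_vA\|\leq Ch^{-d(1-2\delta)/2}e^{f(v)}\,.
\]
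\end{lem}

\begin{proof}
Choose uniformly smooth symplectic coordinates $(x,\xi)$ centered at $F^j(\rho)$, in which $E^u=\{\xi=0\}$ and $E^s=\{x=0\}$ at the origin. Quantize them by microlocally unitary operators $U_j$. Microlocally near the origin, $T_j=U_{j+1}MU_j^*$ has the form
\[
T_ju(x)=(2\pi h)^{-d/2}\int e^{iS_j(x,\xi)/h}\,b_j(x,\xi)\,\widehat u(\xi)\,d\xi\,,
\]
where $\widehat u$ is the semiclassical Fourier transform and
\[
S_j=\la\Lambda_j^{-1}x,\xi\ra+O(|x|^3+|\xi|^3)\,.
\]
Here $\Lambda_j$ is the matrix of $dF|_{E^u}$, and a constant phase has been absorbed in $b_j$. We have $|b_j(0,0)|=|\det\Lambda_j|^{-1/2}|\sigma_M(F^j\rho)|+O(h)$. By \eqref{e:sym}, $\prod_{j<k}|b_j(0,0)|\leq Ce^{f(v)}$.

Put $D_ju(x)=b_j(0,0)u(\Lambda_j^{-1}x)$ and $\varrho=h^{\frac12-\frac1{20d}}$. Let $\chi\in C_c^\infty(\RR^d)$ be $1$ on the unit ball. Bounding the norm by the $L^2$ norm of the kernel in $(x,\xi)$ gives
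\begin{equation}\label{e:lin}
\|\chi(x/\varrho)(T_j-D_j)\chi(hD_x/\varrho)\|\leq Ch^{-d/2}\varrho^d(\varrho^3/h+\varrho)\leq Ch^{3/10}.
\end{equation}
Let $C_*$ be a common bound for $\|M\|$, $\|D_j\|$, $\|\Lambda_j^{\pm1}\|$ and $e^{|f|}$. Choose $\kappa$ so that $C_*^k\leq h^{-1/(100d)}$. Modulo $O(h^\infty)$, the range of $G_j=D_{j-1}\cdots D_0U_0A$ is localized in position and in frequency to a ball of radius $O(C_*^j\eps)=o(\varrho)$. So \eqref{e:Eg}, at the scale $\varrho$, and \eqref{e:lin} give
\[
M_{v_{j+1}v_j}U_j^*G_j=U_{j+1}^*G_{j+1}+O(C_*^jh^{3/10})\,.
\]
Summing the errors, $M_vA=U_k^*G_k+O(h^{1/4})$. It follows that
\[
\|A'M_vA\|\leq C\|\chi(x/C\eps)\,D_{k-1}\cdots D_0\,\chi(hD_x/C\eps)\|_{\rm HS}+O(h^{1/4})\,.
\]
The Hilbert--Schmidt norm is at most $Ch^{-d/2}\eps^d\prod|b_j(0,0)|$. The error is absorbed since $e^{f(v)}\geq h^{1/100}$.
\end{proof}

\subsection{A matrix indexed by itineraries}

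We cut words by a stopping time, as was done for Schottky groups in \cite{BD}. A {\em piece} is a word $v$ with $\psi(v)\geq\log(1/\eps)$ such that no shorter initial subword has this property. Then $\psi(v)=\log(1/\eps)+O(1)$, and $|v|$ is comparable to $\log(1/h)$. A {\em block} is a concatenation $W=uv$ of two pieces. Let $N_2=O(\log(1/h))$ be the largest length of a block.

Fix a large constant $C'$. For each block $W=uv$ choose a point of $\cT$ following $u$ up to time $0$ and $v$ afterwards. Let $A_W$ be a cutoff to the ball of radius $C'\eps$ around this point. Let $\Pi_W$ be the projector given by Lemma \ref{l:rank}, $V_W$ its range, and $V=\bigoplus_WV_W$ the external orthogonal sum.

Suppose that $W=uv$ and $W'=u'v'$ can be concatenated. Choose a trapped orbit following $WW'$, and write $vu'=w_1\cdots w_l$ with $|w_i|\leq\kappa\log(1/h)$. The number $l$ can be bounded independently of $h$ and $\delta$. Let $A_i$ be a cutoff to the ball of radius $C'\eps$ around the point of the orbit between $w_i$ and $w_{i+1}$. We define
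\[
X_{W'W}=\Pi_{W'}A_{W'}M_{w_l}A_{l-1}^2\cdots A_1^2M_{w_1}A_W\Pi_W\,.
\]
For all other pairs we put $X_{W'W}=0$. This defines $X:V\to V$.

\begin{lem}\label{l:X}
There are a constant $C_3$, independent of $\delta$, and an operator $\Gamma$, scalar on each $V_W$, with $\|\Gamma^{\pm1}\|\leq h^{-C_3}$, such that for any $\eta>0$, $\Gamma X\Gamma^{-1}$ is the sum of an operator of norm at most $h^\eta$ and an operator of rank $O(h^{-m'-C_3(1-2\delta)-2\eta})$.
\end{lem}

\begin{proof}
By \eqref{e:diam}, Lemma \ref{l:disp} applies to each of the $l$ factors. Hence
\[
\|X_{W'W}\|\leq Ch^{-ld(1-2\delta)/2}e^{f(v)+f(u')}\,.
\]
Let $\Gamma=e^{(f(v)-f(u))/2}$ on $V_{uv}$. Since $\dim V_W=O(h^{-d(1-2\delta)})$, we get for a suitable $C_3$
\begin{equation}\label{e:ent}
\|(\Gamma X\Gamma^{-1})_{W'W}\|_{\rm HS}^2\leq Ch^{-C_3(1-2\delta)}e^{f(W)+f(W')}\,.
\end{equation}
If $P(g)<0$, the sum of $e^{g(v)}$ over all words converges \cite{Bo}. We apply this to $g=pf-(1-p/2)m'\psi$. As $\psi(W)=2\log(1/\eps)+O(1)$,
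\[
\sum_We^{pf(W)}\leq C\eps^{-(2-p)m'}\,.
\]
Call $W$ {\em heavy} if $e^{f(W)}\geq\eps^{m'}$, and {\em light} otherwise. Then
\[
\#\{\text{heavy }W\}\leq C\eps^{-2m'}\leq Ch^{-m'},\qquad
\sum_{W\text{ light}}e^{f(W)}\leq C\eps^{-m'}\,.
\]
The heavy rows and columns contribute rank $O(h^{-m'-d(1-2\delta)})$. By \eqref{e:ent}, the rest of the matrix has squared Hilbert--Schmidt norm $O(h^{-m'-C_3(1-2\delta)})$. The number of its singular values exceeding $h^\eta$ is at most $h^{-2\eta}$ times this quantity.
\end{proof}

\subsection{Proof of Theorem \ref{t:3}}

Fix $\delta$ and $\eta$ with $m'+C_3(1-2\delta)+2\eta<m$. Let $N=\lfloor L\log(1/h)\rfloor$, with $L$ large. Every word of length $N$ has a unique decomposition
\[
w=w_-W_0\cdots W_Kw_+\,,\qquad W_i=u_iv_i\,,
\]
in which $|w_-|=N_1$ and blocks are read off one after another until fewer than $N_1+N_2$ steps remain. Then $N_1\leq|w_+|<N_1+N_2$, and $L/C\leq K\leq CL$.

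We claim that, uniformly in $w$,
\begin{equation}\label{e:fac}
\begin{split}
M_w={}&(M_{v_Kw_+}A_{W_K})\,X_{W_KW_{K-1}}\cdots X_{W_1W_0}\\
&\qquad\times(\Pi_{W_0}A_{W_0}M_{w_-u_0})+O(h^\infty)\,.
\end{split}
\end{equation}
Take $\rho\in\cT$ following $w$. Each cutoff on the right is placed at a time $j\in[N_1,N-N_1]$. The orbit used to define it agrees with $w$ on a stretch containing a whole piece before that time and a whole piece after it. By \eqref{e:diam}, if $C'$ is large, its symbol equals $1$ near the closed ball of radius $C_1\eps$ around $F^j(\rho)$. By Lemma \ref{l:sh}, every $\eps$-chain following $w$ is in that ball at time $j$. Lemma \ref{l:chain} therefore lets us insert the squares of these cutoffs into $M_w$, one at a time, with errors $O(h^\infty)$. Replacing $A_W^2$ by $A_W\Pi_WA_W$ gives \eqref{e:fac}.

We sum \eqref{e:fac} over the words with given $K$ and given lengths $k_i=|W_i|$. The stopping rule only involves these lengths. So the sum is, modulo $O(h^\infty)$,
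\[
Y_+\,(P_{k_K}XP_{k_{K-1}})\cdots(P_{k_1}XP_{k_0})\,Y_-\,,
\]
where $P_k$ projects $V$ onto the blocks of length $k$. The operators $Y_-:L^2\to V$ and $Y_+:V\to L^2$ collect the outer factors in \eqref{e:fac}. They involve words of length at most $N_1+2N_2$, so $\|Y_\pm\|\leq h^{-C}$ with $C$ independent of $L$ and $N_0$.

Now $\Gamma$ commutes with $P_k$. By Lemma \ref{l:X}, the product above is the sum of an operator of norm $O(h^{\eta K-2C-2C_3})$ and one of rank $O(Kh^{-m'-C_3(1-2\delta)-2\eta})$. The number of choices of $K,k_0,\dots,k_K$ is bounded by a power of $\log(1/h)$. For $L$ large enough, $M^N$ thus satisfies the hypothesis of Lemma \ref{l:count} with $\cR=O(h^{-m''})$ for some $m''<m$.\qed

\subsection{Proof of Theorem \ref{t:4}}

Take $p=1$ and $0<m\leq\mu$. Convexity of the pressure and the variational principle give
\[
2P\big(\alpha\tau-\tfrac{1+m}2\varphi\big)\leq P(2\alpha\tau-\varphi)+P(-m\varphi)\leq\lambda_{\max}(\mu-m-\sigma(\alpha))\,.
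\]
This is negative for $m>\mu-\sigma(\alpha)$, which proves the first claim.

Next take $m=\mu$. The left side of \eqref{e:P} vanishes at $p=0$, and its derivative in $p$ there is $\int(\alpha\tau-\frac{1-\mu}2\varphi)\,d\nu_0$. If $\alpha<\alpha_*$ the derivative is negative. So \eqref{e:P} holds for some small $p>0$, and then also for some $m<\mu$.

Finally, $\nu_0$ has entropy $\mu\int\varphi\,d\nu_0$. The variational principle for $\gamma_{\rm cl}\tau-\varphi$ gives $\gamma_{\rm cl}\int\tau\,d\nu_0\leq(1-\mu)\int\varphi\,d\nu_0$, that is, $\gamma_{\rm cl}\leq2\alpha_*$. Equality means that $\gamma_{\rm cl}\tau-\varphi$ and $-\mu\varphi$ have the same equilibrium state. As both have pressure zero, this happens exactly when they have equal sums over all periodic orbits \cite{Bo}. That is the exceptional case in the statement.\qed

\section{Construction of the obstacles}\label{s:obs}

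Let $\Theta$ be a diagonal $D\times D$ matrix with entries in $(0,1)$, and let $c_{ik}\in\RR^D$ be given for $1\leq i\neq k\leq J$. For $\omega\in\Sigma$ put
\[
u(\omega)=\sum_{j\geq0}\Theta^jc_{\omega_j\omega_{j+1}}\,,\qquad
s(\omega)=\sum_{j\geq0}\Theta^jc_{\omega_{-j}\omega_{-j-1}}\,.
\]
These are the unstable and stable coordinates of an affine horseshoe. Reversing $\omega$ exchanges them. We assume that
\begin{equation}\label{e:sep}
\omega_0=\omega_0'\,,\ u(\omega)=u(\omega')\ \Longrightarrow\ \omega_1=\omega_1'\,.
\end{equation}
Then $(\omega_0,u,s)$ determines $\omega$, and we give $\Sigma$ the metric
\begin{equation}\label{e:met}
|\omega_0-\omega_0'|+|u(\omega)-u(\omega')|+|s(\omega)-s(\omega')|\,.
\end{equation}

\begin{thm}\label{t:5}
Assume \eqref{e:sep}. For every $n\geq J^2\binom{D+2}2+D$ there is an Ikawa configuration of $J$ obstacles in $\RR^n$ whose itinerary map $\cT\to\Sigma$ is bi-Lipschitz for the metric \eqref{e:met}.
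\end{thm}

Tao \cite{Ta} used extra dimensions in a similar spirit, to embed prescribed dynamics into potential wells. We first construct the broken rays, and then fit convex mirrors to them.

\subsection{Convex bodies with prescribed normals}

The following lemma is close to results of Ghomi \cite{Gh}; we give a direct proof.

\begin{lem}\label{l:conv}
Let $q(w)=(w,g(w))\in\RR^n$ and $\bn(w)\in\RR^n$ be smooth functions on an open ball $\BB\subset\RR^k$, and let $\mathcal W\subset\BB$ be compact. Suppose that for each $w\in\mathcal W$ the function $\la\bn(w),q(\cdot)\ra$ has a critical point at $w$ and a negative definite Hessian throughout $\BB$. Then any open ball containing $q(\mathcal W)$ contains a compact convex body, with smooth boundary of positive curvature, whose boundary passes through $q(w)$ with outer normal $\bn(w)/|\bn(w)|$ for each $w\in\mathcal W$.
\end{lem}

\begin{proof}
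Write $\bn=(\bn',\bn'')$. On $\mathcal W$ we have $\bn\neq0$ and $\bn'=-{}^t(dg)\,\bn''$. Put
\[
\phi(w,v)=\la\bn''(w),v-g(w)\ra+C|v-g(w)|^2\,.
\]
Then $\phi\circ q=0$, and $\nabla\phi=\bn$ on $E=q(\mathcal W)$. Differentiating $\phi\circ q=0$ twice shows that, at points of $E$, the Hessian of $\phi$ is positive on the tangent space of the graph. The second term adds $2C|dv-dg\,dw|^2$ to it. So for large $C$ it is positive definite at all points of $E$.

For distinct $a,b\in E$, strict concavity gives $\la\nabla\phi(a),b-a\ra<0$. Using Taylor's formula near the diagonal and compactness away from it, we find $0<c<1$ and a compact neighbourhood $E'$ of $E$ such that
\[
\phi(b)\geq\phi_a(b)\defeq\phi(a)+\la\nabla\phi(a),b-a\ra+c|b-a|^2\,,\qquad a,b\in E'\,.
\]
Let $B(b_0,r_0)$ be a slightly smaller concentric ball which still contains $E$, and put
\[
\Phi_0(b)=\max\Big(|b-b_0|^2-r_0^2\,,\ \max_{a\in E'}\phi_a(b)\Big)\,.
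\]
Then $\Phi_0-c|b|^2$ is convex on $\RR^n$, and $\Phi_0=\phi$ on an open set $U\supset E$. Take $\chi\in C_c^\infty(U;[0,1])$ equal to $1$ near $E$. Let $\Phi_1$ be the convolution of $\Phi_0$ with a nonnegative even mollifier, so that $\Phi_1\geq\Phi_0$ and $\nabla^2\Phi_1\geq2c$. If the mollifier has small support, $\chi(\phi-\Phi_1)$ is small in $C^2$.

Hence $\Phi=\Phi_1+\chi(\phi-\Phi_1)$ is smooth, has positive definite Hessian, equals $\phi$ near $E$, and satisfies $\Phi\geq|b-b_0|^2-r_0^2$. The set $\{\Phi\leq0\}$ is the required body.
\end{proof}

\subsection{The broken rays}

For $x,x'\in\RR^D$ define
\begin{gather*}
e_{ik}=c_{ik}-\Theta c_{ki}\,,\qquad V_{ik}(x)=\tfrac14\la(I+\Theta^2)x,x\ra-\la e_{ik},x\ra\,,\\
\ell_{ik}(x,x')=V_{ik}(x)+V_{ki}(x')-\la\Theta x,x'\ra\,,\\
\xi_{ik}(x,x')=\nabla_x\ell_{ik}=\tfrac12(I+\Theta^2)x-\Theta x'-e_{ik}\,.
\end{gather*}
Given $\omega$, let $u_j,s_j$ be the values of $u,s$ at its $j$-th shift, and put
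\[
x_j=u_j+s_j\,,\qquad\xi_j=\tfrac12(I-\Theta^2)(s_j-u_j)\,.
\]
From $u_0=c_{\omega_0\omega_1}+\Theta u_1$ and $s_1=c_{\omega_1\omega_0}+\Theta s_0$ we get $\Theta x_1=u_0+\Theta^2s_0-e_{\omega_0\omega_1}$. This and the same identity for the reversed sequence give
\begin{equation}\label{e:EL}
\xi_{\omega_j\omega_{j\pm1}}(x_j,x_{j\pm1})=\pm\xi_j\,.
\end{equation}
Thus $(x_j)$ is critical for the action $\sum_j\ell_{\omega_j\omega_{j+1}}(x_j,x_{j+1})$.

We want to turn this action into Euclidean length. A mirror has only one normal at each point, but $x_j$ alone does not determine the pair $\{x_{j-1},x_{j+1}\}$. We therefore add a variable which records $\xi_j$ up to sign. Let $w=(x,y)$, with $y$ a symmetric $D\times D$ matrix, so that $w$ has $m_0-1$ coordinates, where $m_0=\binom{D+2}2$. For a small $t>0$ put $w_j=(x_j,t\,\xi_j\otimes\xi_j)$. All these points lie in a compact subset of an open ball $\BB$ independent of $t$ and $\omega$. Define
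\begin{equation}\label{e:Q}
\begin{split}
Q_{ik}(w,w')={}&1-\big(1+\tfrac{t^2}2\ell_{ik}(x,x')\big)^2\\
&-\tfrac{t^2}4\big|y-t\,\xi_{ik}(x,x')^{\otimes2}\big|^2-\tfrac{t^2}4\big|y'-t\,\xi_{ki}(x',x)^{\otimes2}\big|^2.
\end{split}
\end{equation}
By \eqref{e:EL}, both terms on the second line vanish when $(i,k,w,w')=(\omega_j,\omega_{j\pm1},w_j,w_{j\pm1})$. We also have $Q_{ik}(w,w')=Q_{ki}(w',w)$ and
\begin{equation}\label{e:Q2}
Q_{ik}=t^2\big(\la\Theta x,x'\ra-V_{ik}(x)-V_{ki}(x')-\tfrac14|y|^2-\tfrac14|y'|^2\big)+O(t^3)\,,
\end{equation}
where the remainder is a polynomial in $(w,w',t)$.

\begin{lem}\label{l:emb}
For small $t$ there are smooth maps $q_i$ from $\BB$ to the unit sphere of $\RR^n$, and orthonormal vectors $\mathbf e_i$, with the following properties:

{\rm(i)} $\la q_i(w),q_k(w')\ra=Q_{ik}(w,w')$ for $i\neq k$;

{\rm(ii)} $q_i=\mathbf e_i+O(t^{1/2})$, and $t^{3/2}w$ is among the coordinates of $q_i(w)$;

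{\rm(iii)} $\nabla^2_{w'}\la q_i(w),q_i(w')\ra=-t^2(\Theta\oplus0)+O(t^3)$ on $\BB\times\BB$.
\end{lem}

\begin{proof}
Each monomial of $Q_{ik}$ is either $x'^\beta$ times a function of $w$, or $x^\beta$ times a function of $w'$, with $|\beta|\leq2$. Indeed, those free of $y,y'$ have degree at most four. Those containing $y$ are free of $y'$ and have degree at most two in $x'$, and symmetrically for $y'$. Put
\[
G(x)=\big(t^{1/2},(t^{3/2}x^\beta)_{1\leq|\beta|\leq2}\big)\in\RR^{m_0}\,.
\]
By \eqref{e:Q2}, for $i<k$ there are $\RR^{m_0}$-valued polynomials $a_{ik}$ and $a_{ki}$ in $(w,t)$ such that
\[
Q_{ik}=t^2\la\Theta x,x'\ra+t^{3/2}\la a_{ik}(w),G(x')\ra+t^{3/2}\la G(x),a_{ki}(w')\ra\,.
\]
By symmetry the same formula holds for $i>k$.

Inside $\RR^n$ take an orthogonal sum $\RR^D\oplus\bigoplus_{i,k=1}^JE_{ik}$, with $E_{ik}=\RR^{m_0}$. The nonzero components of $q_i(w)$ are
\begin{gather*}
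t\Theta^{1/2}x\in\RR^D\,,\qquad(t^{3/2}w,r_i(w))\in E_{ii}\,,\\
t^{3/2}a_{ik}(w)\in E_{ik}\,,\qquad G(x)\in E_{ki}\qquad(k\neq i)\,,
\end{gather*}
where $r_i>0$ is chosen so that $|q_i|=1$. The only summands shared by $q_i$ and $q_k$ are $\RR^D$, $E_{ik}$ and $E_{ki}$, and this gives (i). In $C^2(\BB)$ we have
\[
r_i^2=1-(J-1)t-t^2\la\Theta x,x\ra+O(t^3)\,.
\]
This gives (ii), with $\mathbf e_i$ the last basis vector of $E_{ii}$. It also gives $\nabla^2r_i=-t^2(\Theta\oplus0)+O(t^3)$. Every other coordinate of $q_i$ is either affine in $w$ or $O(t^{3/2})$ in $C^2$, and (iii) follows.
\end{proof}

The vertices of our broken rays are the points $P_j=q_{\omega_j}(w_j)$. The law of reflection asks for the normal at $P_0$ to be the direction of
\[
\bn(\omega)=\frac{P_1-P_0}{|P_1-P_0|}+\frac{P_{-1}-P_0}{|P_{-1}-P_0|}\,.
\]

\begin{lem}\label{l:nor}
Let $t$ be small and $i=\omega_0$. The function $\la\bn(\omega),q_i(\cdot)\ra$ has a critical point at $w_0$ and a negative definite Hessian throughout $\BB$. Moreover $\bn(\omega)=\bn_i(w_0)$ for a smooth function $\bn_i$ independent of $\omega$.
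\end{lem}

\begin{proof}
The gradient at $w_0$ is minus that of $|q_i(w)-P_1|+|q_i(w)-P_{-1}|$. We have $|q_i(w)-q_k(w')|^2=2-2Q_{ik}(w,w')$, and the second line of \eqref{e:Q} vanishes to second order at $(w_0,w_{\pm1})$. So each distance has the same gradient as $\sqrt2(1+\frac{t^2}2\ell_{i\omega_{\pm1}}(x,x_{\pm1}))$. The two gradients cancel by \eqref{e:EL}.

Next, $|P_{\pm1}-P_0|=\sqrt2+O(t^2)$, and
\[
\la\bn(\omega),q_i(w)\ra=\sum_\pm\frac{Q_{i\omega_{\pm1}}(w,w_{\pm1})-\la q_i(w_0),q_i(w)\ra}{|P_{\pm1}-P_0|}\,.
\]
By \eqref{e:Q2} and Lemma \ref{l:emb}(iii), the Hessian is
\[
\sqrt2\,t^2\Big(\big(\Theta-\tfrac12(I+\Theta^2)\big)\oplus(-\tfrac12I)\Big)+O(t^3)
=-\frac{t^2}{\sqrt2}\big((I-\Theta)^2\oplus I\big)+O(t^3)\,.
\]
It is negative definite for small $t$, uniformly in $\omega$ and $w$.

Now fix $t$. By \eqref{e:sep}, the compact sets $S_k=\{(x_0,\xi_0):\omega_0=i,\ \omega_1=k\}$ are disjoint. On $S_k$ we can solve \eqref{e:EL} for $x_1$ and then for $\xi_1$, so $w_0$ and $w_1$ are polynomials in $(x_0,\xi_0)$. Hence there is a smooth $\mathbf p:\RR^{2D}\to\RR^n$ with $(P_1-P_0)/|P_1-P_0|=\mathbf p(x_0,\xi_0)$ whenever $\omega_0=i$. Reversing $\omega$ preserves $w_0$, changes the sign of $\xi_0$ and exchanges $P_{\pm1}$. Therefore
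\[
\bn(\omega)=\mathbf p(x_0,\xi_0)+\mathbf p(x_0,-\xi_0)\,.
\]
By a theorem of Schwarz \cite{Sc}, a smooth function invariant under a compact linear group is a smooth function of any set of generators of the invariant polynomials. For $(x,\xi)\mapsto(x,-\xi)$ the entries of $x$ and $t\,\xi\otimes\xi$ are such generators. This gives $\bn_i$.
\end{proof}

\subsection{Proof of Theorem \ref{t:5}}

Fix $t$ so small that Lemma \ref{l:nor} holds and $q_i(\BB)\subset B(\mathbf e_i,1/4)$. After rescaling $w$, Lemma \ref{l:conv} applies to $q_i$, $\bn_i$ and $\mathcal W=\{w_0:\omega_0=i\}$. It gives an obstacle $\cO_i$ with closure in $B(\mathbf e_i,1/4)$. The distance from $\mathbf e_k$ to the segment $[\mathbf e_i,\mathbf e_j]$ exceeds $1$ when $k\notin\{i,j\}$, so we obtain an Ikawa configuration.

For each $\omega$, the point $P_j$ lies on $\partial\cO_{\omega_j}$, and the outer normal there bisects the directions to $P_{j\pm1}$. Thus $(P_j)$ is a billiard trajectory with itinerary $\omega$. Since the itinerary determines the trajectory, these are all the trapped trajectories.

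A point in the domain of $F$ and its pair of reflection points are smooth functions of each other. So distances in $\cT$ are comparable to $|P_0-P_0'|+|P_1-P_1'|$. Suppose that $(\omega_0,\omega_1)=(\omega_0',\omega_1')$. By Lemma \ref{l:emb}(ii) and \eqref{e:EL}, this quantity is comparable in turn to
\[
|x_0-x_0'|+|x_1-x_1'|\,,\qquad|x_0-x_0'|+|\xi_0-\xi_0'|\,,\qquad|u_0-u_0'|+|s_0-s_0'|\,.
\]
For all other pairs both metrics are bounded above and below, by \eqref{e:sep} and compactness.\qed

\section{Application to the fractal Weyl law}\label{s:app}

We now prove Theorem \ref{t:2}. Number the coordinates of $\RR^D$ by $0\leq a<D$, and let $\theta_a\leq1/4$ be the entries of $\Theta$. In both examples $c^0_{ik}=k$, all digits $c^a_{ik}$ are integers, and two digits with the same $a$ differ by at most $1/(4\theta_a)$. Two series in $\theta_a$ whose digits first disagree at index $j$ then differ by an amount between $\theta_a^j/2$ and $C\theta_a^j$. In particular \eqref{e:sep} holds, and Theorem \ref{t:5} provides the obstacles.

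Put $n_a=\lceil\log\eps/\log\theta_a\rceil$. The {\em pattern} of $\omega$ at scale $\eps$ consists of $\omega_0$ and the digits
\[
c^a_{\omega_j\omega_{j+1}}\,,\quad c^a_{\omega_{-j}\omega_{-j-1}}\,,\qquad0\leq j<n_a\,,\quad0\leq a<D\,.
\]
Points of $\cT$ with the same pattern are within $C\eps$ of each other, and points with different patterns are at least $\eps/C$ apart. So the number of $\eps$-cubes meeting $\cT$ is comparable to the number of patterns. Also, $H_\eps(\nu)$ is at most the entropy of the pattern plus a constant independent of $\nu$ and $\eps$. Below, $H(\cdot)$ and $H(\cdot\,|\,\cdot)$ denote Shannon entropies for an invariant measure $\nu$.

\subsection{Three obstacles}

Take $J=3$ and $D=2$, so that Theorem \ref{t:5} requires $n\geq9\cdot6+2=56$. Let $\theta_0=1/16$ and $\theta_1=1/4$. Put $c^1_{ik}=1$ if $k=1$, and $c^1_{ik}=0$ otherwise. Let $b_j\in\{0,1\}$ indicate whether $\omega_j=1$.

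It is enough to consider $\eps=16^{-l}$. The pattern then consists of $\omega_j$ for $|j|\leq l$ and $b_j$ for $l<|j|\leq2l$. The only constraint on $(b_j)$ is that two consecutive entries cannot both be $1$. So the number of patterns is comparable to $(2\gamma)^{2l}$, where $\gamma=(1+\sqrt5)/2$. Hence $\cT$ is of pure dimension, and
\[
\mu_M=\frac{\log2+\log\gamma}{\log16}\,.
\]

Let $p=\nu(b_0=1)\leq1/2$. Then
\[
H(b_1|b_0)=g(p)\defeq(1-p)\log(1-p)-p\log p-(1-2p)\log(1-2p)\,.
\]
If $\omega_0\neq1$, then $\omega_0$ and $b_1$ determine $\omega_1$. Thus $H(\omega_1|\omega_0)\leq g(p)+p\log2$. By invariance the backward conditional entropies are the same, and the chain rule gives
\[
H_\eps(\nu)\leq2l\big(g(p)+p\log2\big)+2l\,g(p)+O(1)\,.
\]
The function $g$ is strictly concave, with $g'(p)=\log\big((1-2p)^2/(p(1-p))\big)$. So $g(p)+p\log2\leq\log2$, with equality only at $p=1/3$. Likewise $g(p)\leq\log\gamma$, with equality only at $p=(5-\sqrt5)/10$. These two points are different, and therefore
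\[
\mi\leq\max_{0\leq p\leq1/2}\frac{2g(p)+p\log2}{\log16}<\mu_M\,.
\]
This proves part (a).

\subsection{Many scales}

Fix an integer $A>2/(\beta\eta)$ and let $D=A+1$. For a large integer $m$ and $1\leq a\leq A$ put
\[
m_a=m^{2^a}\,,\qquad\theta_a=m_a^{-1/\beta}\leq1/(4m_a)\,.
\]
The letters are the triples $(\sigma,a,b)$ with $\sigma\in\ZZ/3\ZZ$, $1\leq a\leq A$ and $1\leq b\leq m_a$, numbered from $1$ to $J$ in any order. For $i=(\sigma,a,b)$ and $k=(\sigma',a',b')$, we put $c^{a'}_{ik}=b'$ if $\sigma'=\sigma+1$. All other digits with a positive upper index are $0$. The number $\theta_0\leq1/(4J)$ is chosen last. Note that $n_a\log m_a=\beta\log(1/\eps)+O(1)$ for $a\geq1$.

\medskip\noindent{\em Invariant measures.}
For $a\geq1$ let $p_a^+$ and $p_a^-$ be the probabilities that $c^a_{\omega_0\omega_1}\neq0$ and that $c^a_{\omega_1\omega_0}\neq0$. These $2A$ events are disjoint, so $\sum_a(p_a^++p_a^-)\leq1$. By invariance, each future digit with upper index $a$ has entropy at most $\log2+p_a^+\log m_a$, and each past digit at most $\log2+p_a^-\log m_a$. Subadditivity gives
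\[
H_\eps(\nu)\leq2n_0\log J+\sum_{a=1}^An_a\big(2\log2+(p_a^++p_a^-)\log m_a\big)+O(1)\,.
\]
Since $\sum_a1/\log m_a\leq1/\log m$, it follows that
\[
2\mi\leq\beta+\frac{2\beta\log2}{\log m}+\frac{2\log J}{\log(1/\theta_0)}\,.
\]
Taking $m$ large and then $\theta_0$ small, we get $\mi<\beta/2+\eta$.

\medskip\noindent{\em Hausdorff dimension.}
Consider the sequences
\begin{equation}\label{e:seq}
\omega_j=(|j|\bmod3,\,a_j,\,b_j)\,.
\end{equation}
They belong to $\Sigma$, and their first entries increase away from time $0$ in both directions. Take $a_j=1$ for all $j$, and $b_j$ arbitrary. The coordinates of $u$ and $s$ with index $1$ are $\sum_{j\geq0}\theta_1^jb_{j+1}$ and $\sum_{j\geq0}\theta_1^jb_{-j-1}$. They range independently over a self-similar Cantor set of dimension $\log m_1/\log(1/\theta_1)=\beta$. So a Lipschitz image of $\cT$ contains the square of that set, and $2\mu_H\geq2\beta$.

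\medskip\noindent{\em Minkowski dimension.}
In \eqref{e:seq} take $a_j=a$ for $n_{a+1}<|j|\leq n_a$, where $n_{A+1}=0$, and $a_j=1$ for the remaining $j$. For $1\leq|j|\leq n_1$ the entry $b_j$ is then part of the pattern. Since $n_{a+1}\leq n_a/2+1$, the number of patterns is at least
\[
\prod_{a=1}^Am_a^{2(n_a-n_{a+1})}\geq c\,\eps^{-A\beta}
\]
for all small $\eps$. The lower Minkowski dimension of $\cT$ is therefore at least $A\beta>2/\eta$. This proves part (b) and completes the proof of Theorem \ref{t:2}.\qed

\end{document}
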